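\documentclass{amsart}

\usepackage{amssymb,tikz}

\title{Real-analytic energy levels without periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}

\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\begin{abstract}
For every $n\geq 2$ we construct a proper real-analytic function $H:\R^{2n}\to\R$ with a regular energy level, diffeomorphic to $S^{2n-1}$, on which the Hamiltonian flow has no periodic orbits. Thus the Hamiltonian Seifert conjecture fails in the real-analytic category in every dimension $2n\geq4$, and a real-analytic energy level in $\R^4$ need not admit any system of transversal sections. We first show that a smooth hypersurface whose characteristic foliation is transversely analytic is symplectomorphic to a real-analytic one. We then construct transversely analytic Hamiltonian plugs without periodic orbits. In dimension four the plug is obtained by inserting into itself an integrable plug whose twist singularities are modeled on two cubic forms and cancel exactly.
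\end{abstract}

\subjclass[2020]{(Primary) 37J46 (Secondary) 37C27 53D05 32C05}
\keywords{Hamiltonian dynamics, periodic orbits, Seifert conjecture, real-analytic hypersurfaces, plugs}

\maketitle

\tableofcontents

\section{Introduction}

Periodic orbits are the starting point for the global study of Hamiltonian flows with two degrees of freedom. They bound the disk-like global surfaces of section found by Hofer, Wysocki and Zehnder on strictly convex energy levels in $\R^4$ \cite{convex}, and they form the binding of the systems of transversal sections on generic star-shaped levels \cite{fols}. De Paulo and Salom\~ao \cite{dPS} constructed such systems slightly above a strictly convex critical level containing a saddle-center. Liu and Salom\~ao \cite{LS1,LS2} obtained them for the restricted three-body problem with nearly equal masses and for Hill's lunar problem.

In all these works the periodic orbits come from a convexity or contact type property of the level. Such a property yields a periodic orbit on a compact level in any $\R^{2n}$ \cite{Ra,We,Vi}, but it can be hard to verify. Without it, one still knows that almost every regular level of a proper smooth Hamiltonian carries a periodic orbit \cite{HZ,St}. Since the Hamiltonians of classical mechanics are real-analytic, it is natural to ask whether analyticity rules out the exceptional levels.

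The assertion that every compact regular energy level in $\R^{2n}$ carries a periodic orbit is known as the Hamiltonian Seifert conjecture, see the survey \cite{Gi3}. For $2n\geq 6$, smooth counterexamples go back to Ginzburg \cite{Gi1,Gi2} and Herman \cite{He}, and simpler ones were given in \cite{Ke,GRZ}. In $\R^4$, Ginzburg and G\"urel \cite{GG} found a counterexample of class $C^2$. It builds on the $C^1$ flows on $S^3$ due to Schweitzer \cite{Sch} and, in the volume-preserving case, to G. Kuperberg \cite{GK}. If no conservation law is imposed, there are smooth aperiodic flows on $S^3$ by K. Kuperberg \cite{KK}, and also real-analytic ones \cite{GKK,Gh}. In the positive direction, Fish and Hofer \cite{FH} and Prasad \cite{Pr} proved that compact regular levels in $\R^4$ always contain proper closed invariant sets. To our knowledge, no real-analytic counterexample to the Hamiltonian Seifert conjecture has been given in any dimension.

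In this paper we give real-analytic counterexamples in all dimensions $2n\geq 4$.

The Hamiltonian examples above are made by inserting plugs, that is, by changing a hypersurface inside small balls. A real-analytic hypersurface cannot be changed in this way. Approximation alone does not help either, because the absence of periodic orbits is not an open condition. Our first observation is that only the holonomy matters. If the space of local orbits of a smooth hypersurface has a real-analytic structure preserved by the flow, then a small symplectomorphism makes the hypersurface real-analytic. The problem is therefore to build plugs which carry such a structure.

For $2n\geq 6$ a plug of the usual type can be adapted. In dimension four we follow the self-insertion idea of K. Kuperberg, in which the periodic orbits of a plug are led into its own trapped set. Her argument needs a first integral which increases at each insertion. In a conservative plug the first integral is critical along the periodic orbits, whereas it is regular along the trapped set, so this inequality fails on one side of each periodic orbit. We fill that side with an invariant open set which entering orbits cannot reach, and where no inequality is needed. This set must itself contain only finitely many periodic orbits, and it must be accessible without meeting the inserted orbits. Both requirements ask for the exact cancellation of unbounded twists. We obtain it from a monkey saddle and a second cubic singularity with the same passage times.

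The mirror construction of plugs is due to Wilson \cite{Wi}, and conservative versions of his plug appear in \cite{GK,Ci}. The idea of gluing analytic pieces abstractly and then appealing to the Morrey--Grauert theorem is taken from the non-conservative case \cite{GKK,Gh}. Proposition \ref{prop_approx} is a local version of the argument by which Kutzschebauch and Loose \cite{KL} proved that the real-analytic structure of a symplectic manifold is unique.

We introduce transverse analytic structures in \S\ref{sec_transverse} and state the results in \S\ref{sec_main} and \S\ref{sec_applications}. Section \ref{sec_proof} reduces the main theorems to five propositions, whose proofs occupy Sections \ref{sec_approx} to \ref{sec_high}. Appendix \ref{ap} lists the classical facts that we use. Throughout, smooth means $C^\infty$ and analytic means real-analytic.

\subsection{Transverse analytic structures}\label{sec_transverse}
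Let $(W,\omega)$ be a symplectic manifold of dimension $2n$ and let $Y\subset W$ be a smooth hypersurface. The leaves of the line field $\ker\omega|_Y$ are the \emph{characteristics} of $Y$. If $Y$ is a regular level of $H$, they are the orbits of the vector field $X_H$ given by $i_{X_H}\omega=-dH$.

\begin{definition}
A transverse analytic structure on $Y$ is given by an open cover $\{U_i\}$ of $Y$ and smooth submersions $F_i:U_i\to\R^{2n-2}$ such that
\begin{itemize}
\item $\omega|_{U_i}=F_i^*\omega_i$ for an analytic symplectic form $\omega_i$;
\item near each point of $U_i\cap U_j$, the map $F_j$ is the composition of $F_i$ with an analytic diffeomorphism.
\end{itemize}
A function which is locally an analytic function of $F_i$ is called an analytic first integral. Two structures agree if they have the same analytic first integrals.
\end{definition}

The maps $F_i$ are locally constant along characteristics. Every transversal inherits an analytic structure, for which $\omega$ and the holonomy maps are analytic. Two structures which are defined along a segment of a characteristic, and agree near one of its points, agree near the whole segment. An analytic hypersurface of an analytic symplectic manifold has a natural transverse analytic structure, given by analytic flow boxes.

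\subsection{Main statement}\label{sec_main}

\begin{theo}\label{main1}
For every $n\geq 2$ there exists a proper real-analytic function $H:\R^{2n}\to\R$ such that $0$ is a regular value, $H^{-1}(0)$ is diffeomorphic to $S^{2n-1}$, and the Hamiltonian flow of $H$ for the standard symplectic form has no periodic orbits on $H^{-1}(0)$. The level can be taken arbitrarily $C^0$-close to an ellipsoid.
\end{theo}

This will follow from a more general result.

\begin{theo}\label{main2}
Let $(W,\omega)$ be a real-analytic symplectic manifold of dimension at least four. Let $Y\subset W$ be a closed coorientable real-analytic hypersurface with finitely many closed characteristics. Then the inclusion of $Y$ is a $C^0$-limit of smooth embeddings whose images are real-analytic hypersurfaces without closed characteristics.
\end{theo}

\subsection{Applications}\label{sec_applications}
The first consequence shows that analyticity cannot replace the geometric hypotheses in the results of \cite{convex,fols}.

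\begin{corollary}
There is a real-analytic energy level in $\R^4$, diffeomorphic to $S^3$, containing no compact surface whose interior is transverse to the flow and whose boundary, possibly empty, consists of periodic orbits. In particular, it admits no global surface of section and no system of transversal sections.
\end{corollary}

Indeed, on the level of Theorem \ref{main1} such a surface would be closed, and the exact form $\omega$ would be an area form on it.

The proof of Theorem \ref{main2} also allows us to destroy only some of the closed characteristics, see Remark \ref{rem_some}. Applied to an irrational ellipsoid, it gives the following statement.

\begin{corollary}\label{cor_k}
For $n\geq 2$ and $0\leq k\leq n$, there is a real-analytic hypersurface in $\R^{2n}$, diffeomorphic to $S^{2n-1}$, with exactly $k$ closed characteristics.
\end{corollary}

The case $n=2$, $k=1$ contrasts with strictly convex levels in $\R^4$, which carry two or infinitely many periodic orbits \cite{convex}.

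\subsection{An open question}
We do not know whether $H$ in Theorem \ref{main1} can be a polynomial. Our construction relies on identities between holonomy maps which hold exactly. They survive a change of symplectic coordinates, but we see no reason for them to survive polynomial approximation of $H$.

\section{Proof of the main statement}\label{sec_proof}

The proof has two independent parts. Propositions \ref{prop_approx} and \ref{prop_real} turn transverse analyticity into analyticity. Propositions \ref{prop_int}, \ref{prop_four} and \ref{prop_high} construct the plugs.

\begin{prop}\label{prop_approx}
Let $(W,\omega)$ be an analytic symplectic manifold, $V\subset W$ an open set and $K\subset V$ a compact set. Suppose that $V$ has a second analytic structure, compatible with its smooth structure, in which $\omega$ is also analytic. Then there are compactly supported symplectomorphisms $\psi$ of $W$, arbitrarily $C^\infty$-close to the identity, which are analytic near $K$ as maps from the second structure to the first.
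\end{prop}

\begin{prop}\label{prop_real}
Let $Y$ be a closed coorientable smooth hypersurface in an analytic symplectic manifold $(W,\omega)$. If $Y$ has a transverse analytic structure, then there are compactly supported symplectomorphisms $\psi$ of $W$, arbitrarily $C^\infty$-close to the identity, such that $\psi(Y)$ is analytic.
\end{prop}

Let $d=n-1$ and $\T^d=\R^d/\Z^d$. Consider
$$\NN_d=\T^d\times\R^d\times\R^2\ni(\theta,r,t,s),\qquad \omega=\sum_{i=1}^d dr_i\wedge d\theta_i+ds\wedge dt.$$
The characteristics of the flat hypersurface $\Pi=\{s=0\}$ are the lines directed by $\partial_t$.

\begin{definition}
A plug is a properly embedded smooth hypersurface $P\subset\NN_d$ with the following properties.
\begin{itemize}
\item[(P1)] $P$ coincides with $\Pi$ outside a compact set, and there is a diffeomorphism $\Pi\to P$ which is the identity outside a compact set.
\item[(P2)] A characteristic going from $t=-\infty$ to $t=+\infty$ has the same coordinates $(\theta,r)$ at both ends.
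\item[(P3)] Some characteristic coming from $t=-\infty$ is trapped, that is, it does not go to $t=+\infty$.
\item[(P4)] $P$ has a transverse analytic structure for which $\theta$ and $r$ are analytic first integrals outside a compact set.
\end{itemize}
\end{definition}

The next proposition provides an integrable plug with $d=1$. It still has closed characteristics. Property (iii) says that each of them can be reached while avoiding the characteristics which enter or leave through a fixed window. Let $J=[-\frac18,\frac18]\subset\T^1$.

\begin{prop}\label{prop_int}
There exist a plug $\Sigma\subset\NN_1$ and $T>0$ with the following properties.
\begin{itemize}
\item[(i)] $\Sigma$ differs from $\Pi$ only within a compact subset of $\{|r|<1,|t|<T\}$, and $r$ is constant on characteristics. A characteristic which meets one of the sets $\{t=-T\}$, $\{t=T\}$ meets the other if and only if $r\neq0$ on it.
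\item[(ii)] $\Sigma$ has exactly ten closed characteristics $O_1,\dots,O_{10}$.
\item[(iii)] Let $\RR$ be the union of the characteristics which meet $\{|t|=T,\ \theta\in J,\ r\leq2\}$. There is a connected open set $\Omega\subset\Sigma\setminus\RR$ containing $\Sigma\cap\{r>2\}$ such that, for each $j$, either $O_j\subset\Omega$ or the following holds. There is a local transversal with coordinates $(x,y)$, centered at a point of $O_j$, on which
$$\omega=dy\wedge dx,\qquad r=O\big((x^2+y^2)^{3/2}\big),\qquad \{y<0\}\subset\Omega.$$
\end{itemize}
\end{prop}

Inserting $\Sigma$ into itself, we prove

\begin{prop}\label{prop_four}
There exists a plug in $\NN_1$ without closed characteristics.
\end{prop}

The higher dimensional case does not need self-insertion.

\begin{prop}\label{prop_high}
For every $d\geq2$ there exists a plug in $\NN_d$ without closed characteristics.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main2}]
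Choose a point on each closed characteristic of $Y$. Take analytic Darboux coordinates on an analytic transversal through it, extend them as first integrals, and apply (A4) of Appendix \ref{ap}. We get a small smooth symplectic chart $B^{2d}\times(-\rho,\rho)^2\ni(w,t,s)$, centered at the point, in which $Y=\{s=0\}$ and the components of $w$ are analytic first integrals. We take these charts pairwise disjoint.

Let $P\subset\NN_d$ be a plug without closed characteristics. The map
$$(\theta,r,t,s)\mapsto(\theta,\epsilon r,\sqrt\epsilon\,t,\sqrt\epsilon\,s)$$
multiplies $\omega$ by $\epsilon$ and takes plugs to plugs. We may thus assume that the compact sets in (P1) and (P4) lie in $\{|r|<c\epsilon,\ |t|,|s|<c\sqrt\epsilon\}$, with $c$ fixed and $\epsilon$ as small as we wish. Polar coordinates with radii $\sqrt{(r_i+2c\epsilon)/\pi}$ give an analytic symplectic embedding of $\T^d\times\{|r|<c\epsilon\}$ into $\R^{2d}$, with image of diameter $O(\sqrt\epsilon)$. Translate it so that the initial coordinates of a trapped characteristic go to $w=0$. In each chart, replace the corresponding part of $Y$ by the image of $P$. The resulting hypersurface $Y'$ is the image of an embedding of $Y$ which is $C^0$-close to the inclusion, by (P1). It has a transverse analytic structure, by (P4).

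Suppose that $Y'$ has a closed characteristic. It is not contained in a copy of $P$, so it leaves every copy that it enters. By (P2), replacing each passage by a straight segment gives a closed characteristic of $Y$. The latter runs through the center of one of the charts. Hence the original characteristic enters a copy of $P$ along a trapped characteristic, a contradiction.

Finally apply Proposition \ref{prop_real} to $Y'$. The hypersurface $\psi(Y')$ is analytic, and $\psi$ maps characteristics to characteristics.
\end{proof}

\begin{remark}\label{rem_some}
We may insert plugs along only some of the closed characteristics, using charts which miss the others. The same argument shows that exactly the others survive.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{cor_k}]
The ellipsoid $\{\sum_i|z_i|^2/a_i=1\}\subset\mathbb{C}^n$, with $a_i/a_j$ irrational for $i\neq j$, has exactly $n$ closed characteristics. Apply Theorem \ref{main2}, or Remark \ref{rem_some}, and obtain $H$ from (A3).
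\end{proof}

\section{Proof of Proposition \ref{prop_approx}}\label{sec_approx}

On subsets of $V$, the word analytic will refer to the second structure. Small means as small as we wish in the $C^\infty$-topology. Fix open sets $K\subset V''\Subset V'\Subset V$.

By (A1) there is a diffeomorphism $\chi$ of $W$, close to the identity and supported in a fixed compact subset of $V$, which is analytic on $V'$ as a map into the first structure. The homotopy formula, applied to the short geodesics from $p$ to $\chi(p)$, gives a small compactly supported $1$-form $\sigma_0$ with
$$d\sigma_0=\chi^*\omega-\omega.$$
The right-hand side is analytic on $V'$, because $\omega$ is analytic in both structures. By (A2), $\sigma_0=\sigma_1+df$ on $V'$, with $\sigma_1$ analytic and $f$ smooth. By (A1) there is a small function $g$, compactly supported in $V'$, such that $f+g$ is analytic on $V''$. Then $\sigma=\sigma_0+dg$ is a small compactly supported primitive of $\chi^*\omega-\omega$, and it is analytic on $V''$.

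Following Moser \cite{Mo}, define $X_\tau$, $\tau\in[0,1]$, by $i_{X_\tau}(\omega+\tau d\sigma)=-\sigma$, and let $\phi_\tau$ be its flow. Then $\phi_1^*\chi^*\omega=\omega$. The vector field $X_\tau$ is small, and it is analytic on $[0,1]\times V''$. The trajectories starting near $K$ stay in $V''$, so $\phi_1$ is analytic near $K$. The map $\psi=\chi\circ\phi_1$ has the required properties. \qed

\section{Proof of Proposition \ref{prop_real}}

\begin{lem}\label{lem_atlas}
$Y$ has an analytic structure, compatible with its smooth structure, in which all analytic first integrals are analytic functions.
\end{lem}

\begin{proof}
Cover $Y$ by finitely many compact sets $K_i$, each contained in a smooth chart $(F_i,t_i)$, where $F_i$ belongs to the transverse structure. Suppose that the required structure has been defined near $K=K_1\cup\dots\cup K_{i-1}$. By (A1) there is a smooth function $t_i'$, $C^1$-close to $t_i$, which is analytic near $K\cap K_i$ for this structure. Then $(F_i,t_i')$ is a smooth chart near $K_i$. Near $K\cap K_i$ it is an analytic map with invertible derivative, hence an analytic chart. Shrink the neighborhoods of $K$ and $K_i$ so that they intersect only in this region. This defines the structure near $K\cup K_i$, and we conclude by induction.
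\end{proof}

In this structure $\omega|_Y$ is analytic. Since $Y$ is coorientable, $\ker\omega|_Y$ is orientable, and (A1) gives an analytic $1$-form $\lambda$ on $Y$ which does not vanish on $\ker\omega|_Y$. By (A4), a neighborhood $V$ of $Y$ is symplectomorphic to
$$\big(Y\times(-\epsilon,\epsilon),\ \omega|_Y+d(s\lambda)\big),$$
with $Y$ corresponding to $\{s=0\}$. The product structure is a second analytic structure on $V$, in which both $\omega$ and $Y$ are analytic. Apply Proposition \ref{prop_approx} with $K=Y$. The map $\psi$ is an analytic diffeomorphism near $Y$, so $\psi(Y)$ is an analytic hypersurface of $W$. \qed

\section{Proof of Proposition \ref{prop_int}}

We construct a half of the plug in $\{t<0\}$ and complete it with its mirror image.

\subsection{Rotation invariant hypersurfaces}
Write $z=(t,s)$. Let $S\subset\R^3\ni(r,z)$ be a cooriented surface, given locally by $H(r,z)=0$ with $H>0$ on the positive side. The characteristics of $\T^1\times S\subset\NN_1$ solve
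$$\dot r=0,\qquad\dot\theta=H_r,\qquad\dot t=H_s,\qquad\dot s=-H_t.$$
They project to the level curves $S_r=\{z:(r,z)\in S\}$, which are run with the positive side on the left. Over each critical point of $r|_S$ lies one closed characteristic. The \emph{drift} along an arc of a level curve is the real number $\int d\theta$, computed on a characteristic above the arc. We use three formulas.

\begin{itemize}
\item[(F1)] Let $(x,y)$ be coordinates in the $z$-plane with $dy\wedge dx=ds\wedge dt$. If $H=y-h(r,x)$, the drift from $x_0$ to $x_1$ is $-\partial_r\int_{x_0}^{x_1}h\,dx$.
\item[(F2)] If $H=f(z)\pm r$, the drift is $\pm$ the time taken by the Hamiltonian flow of $f$.
\item[(F3)] If a family of closed level curves encloses the area $A(r)$, the drift around these curves is $\pm A'(r)$. The sign depends only on whether the positive side is the inside.
\end{itemize}
For (F3), note that the time element is $d\ell/|\nabla_zH|$, where $\ell$ is arclength, and that the normal velocity of $S_r$ is $-H_r/|\nabla_zH|$.

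If $\Delta$ denotes the drift measured from a curve in $S$ transverse to the levels, then $(r,\theta-\Delta)$ is a submersion which is constant on characteristics. Moreover $\omega=dr\wedge d(\theta-\Delta)$ on $\T^1\times S$, since both forms are invariant and they agree over the curve.

\subsection{Two cubic forms}
Let
$$f_1=3x^2y-y^3,\qquad f_2=3\sqrt3\,y(x^2+y^2).$$
In polar coordinates, $f_1=\rho^3\sin3\vartheta$ and $f_2=3\sqrt3\rho^3\sin\vartheta$. The origin is their only critical point. The zero set of $f_1$ consists of six rays and that of $f_2$ of two rays. The components of the complement are called sectors. On each ray we fix a short orthogonal segment close to the origin, called a \emph{gate}.

\begin{lem}\label{lem_time}
There is a constant $C>0$ such that, for $f=f_1$ or $f_2$ and small $c\neq0$, the Hamiltonian flow of $f$ on $\{f=c\}$ crosses any sector, from gate to gate, in time
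$$C|c|^{-1/3}-\tau'(c)-\tau''(c).$$
Here $\tau'$ and $\tau''$ are analytic near $c=0$, and each of them depends only on $f$ and on one of the two gates.
\end{lem}

\begin{proof}
Write $f=\rho^3p(\vartheta)$. On $\{f=c\}$ we have $|\dot\vartheta|=3|c|/\rho^2$ and $\rho=(c/p)^{1/3}$. So the whole level curve in a sector is run in time
$$\tfrac13|c|^{-1/3}\int|p(\vartheta)|^{-2/3}d\vartheta.$$
For every sector of $f_1$ and of $f_2$, the integral equals $\frac13\int_0^\pi(\sin\vartheta)^{-2/3}d\vartheta<\infty$.

We must subtract the times spent beyond the gates. Rotate a given ray to the positive $x$-axis, so that its gate lies in $\{x=x_0\}$. Write $f=x^3q(y/x)$, where $q(0)=0\neq q'(0)$. Near the ray, the level curve is $y=x\,q^{-1}(c/x^3)$, and $|\dot x|=|f_y|$. The time spent in $\{x\geq x_0\}$ is therefore
$$\int_{x_0}^\infty\frac{dx}{x^2\,|q'(q^{-1}(c/x^3))|},$$
which is analytic in $c$ near $0$.
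\end{proof}

\subsection{The surface near its critical level}
Let $\Gamma$ be the embedded planar graph of Figure \ref{fig}. It has three vertices $a,b,b'$ and six smooth oriented edges.
\begin{itemize}
\item $E_0$ comes from $t=-\infty$ along the $t$-axis and ends at $a$. The edge $E_5$ starts at $a$ and goes to $t=+\infty$ along the $t$-axis.
\item $E_1$, from $a$ to $b$, and $E_2$, from $b$ to $a$, form a clockwise loop above $E_0\cup E_5$.
\item $E_3$, from $a$ to $b'$, and $E_4$, from $b'$ to $a$, form a counterclockwise loop inside the first one.
\end{itemize}
Near $a$, the edges $E_2,E_3,E_4,E_1,E_0,E_5$ are rays at angles $0,\frac\pi3,\dots,\frac{5\pi}3$. Near $b$ and $b'$ the loops are straight lines. We place $\Gamma$ so that it differs from the $t$-axis only within a compact subset of $\{t<0\}$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[>=stealth]
\draw (-4,0)--(-1.6,0) .. controls (-0.8,0) and (-0.55,0.05) .. (-0.35,0.39)--(0,1)--(0.35,0.39) .. controls (0.55,0.05) and (0.8,0) .. (1.6,0)--(4,0);
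\draw[rounded corners=22pt] (-2.2,1) rectangle (2.2,3.6);
\draw (0,1)--(0.5,1.87) .. controls (0.8,2.4) and (0.7,2.8) .. (0.2,2.8)--(-0.2,2.8) .. controls (-0.7,2.8) and (-0.8,2.4) .. (-0.5,1.87)--(0,1);
\draw[->] (-3,0)--(-2.9,0); \draw[->] (2.9,0)--(3,0);
\draw[->] (-2.2,2.25)--(-2.2,2.35); \draw[->] (2.2,2.35)--(2.2,2.25);
\draw[->] (0.4,1.7)--(0.46,1.8); \draw[->] (-0.46,1.8)--(-0.4,1.7);
\fill (0,1) circle (1.6pt); \fill (0,3.6) circle (1.6pt); \fill (0,2.8) circle (1.6pt);
\node at (0,0.55) {$a$}; \node at (0,3.87) {$b$}; \node at (0,3.08) {$b'$};
\node at (-3,0.3) {$E_0$}; \node at (3,0.3) {$E_5$};
\node at (-2.55,2.3) {$E_1$}; \node at (2.55,2.3) {$E_2$};
\node at (0.9,1.85) {$E_3$}; \node at (-0.9,1.85) {$E_4$};
\node at (0,2.2) {$+$}; \node at (1.45,2.85) {$-$};
\node at (3.3,3.2) {$+$}; \node at (0,-0.2) {$-$};
\end{tikzpicture}
\caption{The level $\Gamma=S_0$ in the $(t,s)$-plane and its coorientation.}
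\label{fig}
\end{figure}

Near $a$, use the coordinates $(x,y)=a-z$ and define $S$ by
$$H=f_1(x,y)-r.$$
Near $b$ and $b'$, use positively oriented Euclidean coordinates centered at the vertex, with the $x$-axis directed along the loop, and define $S$ by
$$H=f_2(x,y)+r.$$
We call these three pieces the vertex patches, and choose the gates inside them. At $r=0$ they reproduce $\Gamma$, with the positive side on the left of each edge.

Along each edge choose symplectic tubular coordinates $(x,y)$ in which the edge is $\{y=0\}$, oriented by $x$. We take them Euclidean where the edge is straight, and equal to $(t,s)$ on the unbounded parts of the $t$-axis. Near a gate, and for small $|r|$, the vertex patch is a graph $y=h(r,x)$ with $h(0,x)=0$. Extend $h$ along the edge by a cut-off in $x$ beyond the gates, keeping $h(0,x)=0$. On the unbounded edges we let $h=0$ away from the gates. For small $\epsilon>0$, the patches and these strips form an embedded cooriented surface over $|r|<\epsilon$, whose zero level is $\Gamma$.

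We may add to $h$ a term $g(r)\beta(x)$, where $g(0)=0$ and $\beta$ is a bump function of integral one supported beyond the gates. By (F1) this changes the drift along the strip by $-g'(r)$. Hence, after shrinking $\epsilon$, we can prescribe the drift along each strip to be any given smooth function of $r$.

For small $r\neq0$, the level $S_r$ consists of a \emph{long curve} $\ell_r$ and a \emph{closed curve} $c_r$. The signs of $f_1$ in the six sectors show that they follow these edges:
$$
\begin{array}{lll}
r>0:\quad & \ell_r\ \text{follows}\ E_0E_1E_2E_5,\quad & c_r\ \text{follows}\ E_3E_4;\\
r<0: & \ell_r\ \text{follows}\ E_0E_5, & c_r\ \text{follows}\ E_1E_2E_3E_4.
\end{array}
$$
By (F2) and Lemma \ref{lem_time}, each passage near $a$ contributes $-C|r|^{-1/3}$ to the drift, and each passage near $b$ or $b'$ contributes $+C|r|^{-1/3}$. In addition, each gate contributes an analytic function of $r$. For $1\leq i\leq4$, let $\delta_i(r)$ be the drift from gate to gate along $E_i$ plus the contributions of its two gates.

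If $r>0$, then $c_r$ passes once near $a$ and once near $b'$. If $r<0$, it passes twice near $a$ and once near each of $b$ and $b'$. In both cases the singular terms cancel. The drift around $c_r$ is thus $\delta_3+\delta_4$ for $r>0$, and $\delta_1+\delta_2+\delta_3+\delta_4$ for $r<0$.

We prescribe the $\delta_i$ to be constant. By (F3), we can choose the constants so that the area enclosed by $c_r$ is
\begin{equation}\label{eq_area}
A(r)=A_\pm-\sqrt2\,|r|\qquad\text{for }0<\pm r<\epsilon,
\end{equation}
with constants $A_\pm>0$. We also prescribe the drift along $E_0$, from $t=-\infty$ to the gate, to be zero. We record two consequences.

\begin{itemize}
\item[(D1)] The drift along the strips of $E_0,\dots,E_4$ is analytic in $r$.
\item[(D2)] For $r>0$, the drift along $\ell_r$ from $t=-\infty$ to a point in the strip of $E_2$ extends continuously to $r=0$.
\end{itemize}
Statement (D2) holds because this part of $\ell_r$ passes once near $a$ and once near $b$.

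\subsection{Completing the surface}
We describe the extension to $r>0$. The case $r<0$ is the same.

Fix $0<r_1<r_2<\epsilon$. Moser's method \cite{Mo} gives a smooth family of area-preserving diffeomorphisms $\Psi_r$, $r\in[r_1,r_2]$, from the round disk $\{\pi|w|^2\leq A(r)\}$ onto the disk bounded by $c_r$. The latter disk misses $\ell_r$, since $\ell_r$ is connected and unbounded. Choose a smooth function $m:[r_1,\infty)\to[r_1,r_2]$ with $m(r)\leq r$, which equals $r$ near $r_1$ and is constant for $r\geq r_2$. Extend $A$ by the formula \eqref{eq_area}, and let $r_*>r_2$ be its zero. For $r\geq r_1$ we redefine
$$S_r=\ell_{m(r)}\cup\Psi_{m(r)}\big(\{\pi|w|^2=A(r)\}\big).$$
The two pieces are disjoint, since $A(r)\leq A(m(r))$. The closed curves shrink to a point at $r=r_*$, called a \emph{center}, where $S$ is a paraboloid in the coordinates $(r,w)$. For $r>r_*+1$, we move the long curve to the $t$-axis by an isotopy with compact support in $\{t<0\}$.

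We obtain a connected surface $S$ which differs from the plane $\{s=0\}$ only within a compact subset of $\{t<0\}$. The critical points of $r|_S$ are $a,b,b'$ and the two centers. The vector field along the level curves has indices $-2,0,0,1,1$ at these points. Their sum is zero. By the Poincar\'e--Hopf theorem, the part of $S$ enclosed by a large rectangle in $\{s=0\}$ is a disk. This gives (P1) for $\T^1\times S$.

By \eqref{eq_area} and (F3), the drift around every closed level curve is $\pm\sqrt2$. So there are no closed characteristics over these curves. There are none over the long curves or over the edges of $\Gamma$ either. Thus $\T^1\times S$ has exactly five closed characteristics.

Define the \emph{core} $\CC\subset S$ as the union of the closed level curves with $r\neq0$, the two centers, the vertex $b'$, and the open edges $E_3$ and $E_4$. It is open, connected, bounded and invariant. Near $a$, it consists of three consecutive sectors and the two rays between them, so it is the half-plane $\{y<0\}$. Near $b$ it is $\{r<0\}=\{y>0\}$, which becomes $\{y<0\}$ after a rotation by $\pi$.

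\subsection{The transverse analytic structure}
Over the vertex patches, $\T^1\times S$ is analytic and we take its natural structure. Over the strip of $E_i$ we use the first integrals $(r,\theta-\Delta)$, where $\Delta$ is measured from the initial gate, or from $t=-\infty$ if $i=0$. This agrees with the natural structure at the initial gate. By (D1) it also agrees with it at the terminal gate, when there is one. So we have a structure over all levels with small $|r|$.

Over the long curves with $r\neq0$ we use $(r,\theta-\Delta)$, with $\Delta$ measured from $t=-\infty$. This agrees with the previous structure at $t\ll0$, hence wherever both are defined.

For each of the two families of closed curves, choose a smooth arc in $S$ crossing each curve once transversely. We take it to begin as a gate and to end as a ray through the center in the coordinates $w$. The drift $\Delta$ from this arc is well defined up to multiples of $\sqrt2$, so the maps $(r,\theta-\Delta)$ define a transverse analytic structure. It agrees with the previous one for small $|r|$, since they agree at the gate. Near the center, it agrees with the natural structure of the hypersurface $\{\pi|w|^2=A(r)\}$, which is analytic in the symplectic coordinates $(\theta,r,w)$. So it extends over the center.

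\subsection{The mirror image and the set $\Omega$}\label{sec_mirror}
The involution
$$\mu(\theta,r,t,s)=(\theta,r,-t,-s)$$
is symplectic and fixes $\{t=s=0\}$ pointwise. Let $\Sigma$ be the union of $(\T^1\times S)\cap\{t\leq0\}$ and its image under $\mu$. After scaling $r$ and $s$ by a common factor, and for large $T$, it differs from $\Pi$ only within a compact subset of $\{|r|<1,|t|<T\}$.

A characteristic coming from $t=-\infty$ with $r\neq0$ reaches a fixed point of $\mu$. It is therefore invariant under $\mu$, which exchanges its ends. This gives (P2). If $r=0$, it converges to the closed characteristic over $a$, which gives (P3). The transverse structures of the two halves agree along the transversal $\{t=s=0\}$, which gives (P4). So $\Sigma$ is a plug satisfying (i) and (ii).

Let $\LL$ be the connected open subset of the doubled surface which is filled by the long curves with $r>0$. Let $\Delta:\LL\to\R$ be the drift from $t=-T$. By (P2), the part of $\RR$ over $\LL$ is $\{r\leq2,\ \theta-\Delta\in J\}$. Hence
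$$\Omega_0=\{\theta-\Delta\notin J\}\cup\{r>2\}\subset\T^1\times\LL$$
is open, connected, invariant under $\mu$, and disjoint from $\RR$.

Pick a point $z_0$ of $E_2$ between its gates. Near $z_0$, the side $r>0$ lies in $\LL$ and the side $r<0$ lies in $\CC$. By (D2), $\Delta$ has a limit $\Delta_0$ at $z_0$. Choose $\theta_0$ with $\theta_0-\Delta_0\notin J$. The characteristics over $E_2$ and over $\CC$ never reach $\{|t|=T\}$. So a small connected open neighborhood $N$ of $(\theta_0,z_0)$ in $\Sigma$ misses $\RR$, and it meets both $\Omega_0$ and $\T^1\times\CC$. Since $\RR$ is invariant under $\mu$, the connected open set
$$\Omega=\Omega_0\cup N\cup(\T^1\times\CC)\cup\mu\big(N\cup(\T^1\times\CC)\big)$$
misses $\RR$.

The closed characteristics over $b'$ and over the centers lie in $\Omega$. For those over $a$ and $b$, the slice $\{\theta=0\}$ is a transversal as required in (iii), by the description of $\CC$ above. The scaling only multiplies $y$ and $r$ by a constant. The mirror images are treated by applying $\mu$. \qed

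\section{Proof of Proposition \ref{prop_four}}

Let $\Sigma$ be as in Proposition \ref{prop_int}. Let $X$ be a vector field directing its characteristics, equal to $\partial_t$ where $|r|\geq1$ or $|t|\geq T$, and let $\Phi^\sigma$ be its flow.

For each $j$ we construct two transversal strips. One goes from the entrance of the plug to $O_j$, and the other goes from the exit to $O_j$. We then change the holonomy by a map $\varphi_j$ across the first strip and by $\varphi_j^{-1}$ across the second. The map $\varphi_j$ will send $O_j$ to a trapped characteristic.

\subsection{The strips}
Fix distinct points $\theta_1,\dots,\theta_{10}$ in the interior of $J$. We write $p=(u,v)$ for points of the plane and set $p_*=(5,0)$.

\begin{lem}\label{lem_strips}
There are a rectangle $Q=(-1,5+\eta)\times(-\delta,\delta)$ and twenty embeddings $e_j^\pm:\overline Q\to\Sigma$, with pairwise disjoint images and with $(e_j^\pm)^*\omega=du\wedge dv$, having the following properties.
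\begin{itemize}
\item[(a)] For $u\leq3$ we have $\theta_j+v\in J$ and
$$e_j^\pm(u,v)=(\theta_j+v,\,u,\,\pm\tau(u),\,0),$$
where $0<\tau\leq T$ and $\tau(u)=T$ for $u\leq1$. If $u\leq2$, the half-lines $\{\theta=\theta_j+v,\ r=u,\ \pm t>\tau(u)\}$ in $\Sigma$ meet none of the twenty images.
\item[(b)] If $u(p)\geq1$, a segment of a characteristic leads from $e_j^-(p)$ to $e_j^+(p)$. We call it the bridge of $p$. The bridges form ten disjoint embedded flow boxes, which miss the points $e_i^\pm(q)$ with $u(q)<1$.
\item[(c)] The bridge of $p_*$ lies in $O_j$.
\item[(d)] If the bridge of $p$ lies in $\RR\cap\{r<1\}$, then
$$u(p)-5-\tfrac16|p-p_*|^2>|r(e_j^-(p))|.$$
\end{itemize}
\end{lem}

\begin{proof}
For each $j$ take a small transversal with coordinates $(x,y)$, centered on $O_j$, on which $\omega=dy\wedge dx$. If $O_j\subset\Omega$, take it inside $\Omega$. Otherwise take the one in Proposition \ref{prop_int}(iii), so small that $|r|<\frac12(x^2+y^2)$ away from the origin. We may assume that these transversals are disjoint, lie in $\{|r|<1,|t|<T\}$, and satisfy $x^2+y^2\leq1$. On each of them introduce the coordinates
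$$u=5+y+x^2,\qquad v=x,$$
so that $\omega=du\wedge dv$.

A point of $\RR$ on one of these transversals has $y\geq0$ and is not the origin. At such a point, $u-5\geq x^2+y^2$ and $|p-p_*|^2\leq3(x^2+y^2)$. Hence
\begin{equation}\label{eq_tip}
u-5-\tfrac16|p-p_*|^2\geq\tfrac12(x^2+y^2)>|r|.
\end{equation}

Let $\gamma_j(u)=(\theta_j,u,0,0)$ for $1\leq u\leq3$. For $|u-5|\leq\eta$, with $\eta$ small, let $\gamma_j(u)$ be the point $(u,0)$ of the $j$-th transversal. Both $\gamma_j(3)$ and $\gamma_j(5-\eta)$ lie in the connected open set $\Omega$, so we can extend $\gamma_j$ over $[3,5-\eta]$ inside $\Omega$. Tangency to $X$ is a condition of codimension two. A generic choice therefore gives ten disjoint embedded arcs which are nowhere tangent to $X$.

Choose a vector field $\xi$ along $\gamma_j$, tangent to $\Sigma$, with $\omega(\gamma_j',\xi)=1$. Since this condition is affine, we can take $\xi=\partial_\theta$ for $u\leq3$ and $\xi=\partial_v$ for $u\geq5-\eta$. Thicken $\gamma_j$ in the direction of $\xi$ to a strip $e_j(u,v)$. We let it equal $(\theta_j+v,u,0,0)$ for $u\leq3$, and let it be given by the coordinates above for $u\geq5-\eta$. Then $e_j^*\omega=f\,du\wedge dv$, with $f>0$ near $v=0$ and $f=1$ on the two end pieces. Replacing $v$ by $\int_0^vf\,dv$, we get $f\equiv1$. For small $\delta$, the strips $|v|\leq\delta$ are embedded and disjoint, $\theta_j+v\in J$, and $e_j(u,v)\in\Omega$ for $2<u\leq5-\eta$.

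Let $\kappa>0$ be small. Let $\tau$ be a smooth function with values in $[\kappa,T]$, equal to $T$ for $u\leq1$ and to $\kappa$ for $u\geq2$. Define $e_j^\pm=\Phi^{\pm\tau(u)}\circ e_j$ for $u\geq1$, and by the formula in (a) for $u\leq1$. Sliding along characteristics does not change the pull-back of $\omega$.

For small $\kappa$, the bridges with $u\geq2$ form disjoint embedded flow boxes. Those with $2<u\leq5-\eta$ miss the invariant set $\RR$, and those with $u\geq5-\eta$ lie in $\{|r|<1,|t|<T\}$. On the other hand, the bridges with $u\leq2$, the points $e_j^\pm(q)$ with $u(q)<1$, and the half-lines in (a) all lie in $\RR\cap(\{r\geq1\}\cup\{|t|\geq T\})$. This proves (a) and (b), and (c) is clear. A bridge in $\RR\cap\{r<1\}$ must have $u>5-\eta$, so (d) follows from \eqref{eq_tip}.
\end{proof}

Denote by $Q_j$ the copy of $Q$ on which $e_j^\pm$ are defined. The two embeddings induce the same analytic structure on $Q_j$. For $u\geq1$ this follows from (b). For $u<3$, both induce the standard structure in the coordinates $(u,v)$.

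\subsection{The holonomy maps}

\begin{lem}\label{lem_phi}
For each $j$ there is a diffeomorphism $\varphi_j$ of $Q_j$, generated by a compactly supported time-dependent Hamiltonian of arbitrarily small $C^0$-norm, such that
\begin{itemize}
\item[(a)] $\varphi_j(p_*)=(0,0)$;
\item[(b)] $u(\varphi_j(p))\geq u(p)-5-\frac16|p-p_*|^2$ for all $p\in Q_j$;
\item[(c)] $\varphi_j$ is analytic near $\{p:u(p)\geq2,\ u(\varphi_j(p))\leq1\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $k=5\beta(u)g(v)$ have compact support in $Q_j$, where $0\leq\beta\leq1$, $\beta=1$ on $[0,5]$, $g(v)=v$ near $0$, and $g'\leq1$. Replacing $g$ by $\nu g(v/\nu)$ with $\nu$ small, we make $k$ as $C^0$-small as we wish. Its Hamiltonian flow satisfies
$$\dot u=-5\beta(u)g'(v)\geq-5,\qquad\dot v=5\beta'(u)g(v).$$
So its time-one map $\varphi^k$ satisfies $\varphi^k(p_*)=(0,0)$ and $u(\varphi^k(p))\geq u(p)-5$.

Fix open sets $\operatorname{supp}k\subset V_1\Subset V_2\Subset Q_j$. By (A1) there is a finite dimensional space $\mathcal H$ of compactly supported functions, analytic on $V_2$, whose $2$-jets at $p_*$ take all values. The map sending $h\in\mathcal H$ to the $1$-jet of $\varphi^h$ at $p_*$ is a submersion at $h=0$ into the manifold of area-preserving $1$-jets.

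By (A1) again, choose a compactly supported $k'$ which is $C^\infty$-close to $k$ and analytic on $V_2$. There is then a small $h\in\mathcal H$ such that
$$\varphi_j=\varphi^{k'}\circ\varphi^h$$
has the same $1$-jet at $p_*$ as $\varphi^k$. This gives (a). Since $\varphi_j$ is $C^2$-close to $\varphi^k$, Taylor's formula gives (b).

The set $V_1$ is invariant under the flow of $k$. So the trajectories defining $\varphi_j$ on $V_1$ stay in $V_2$, and $\varphi_j$ is analytic on $V_1$. Outside $V_1$ the map $\varphi_j$ is close to the identity, so it cannot decrease $u$ by $1$. This gives (c).
\end{proof}

By (A4), the twenty strips have pairwise disjoint symplectic charts $\overline Q\times[-\epsilon_0,\epsilon_0]^2\ni(u,v,t',s')$, with $\omega=du\wedge dv+ds'\wedge dt'$. In each chart $\Sigma=\{s'=0\}$, the strip is $\{t'=s'=0\}$, and $X$ is a positive multiple of $\partial_{t'}$.

Replace $\{s'=0\}$ by a graph $\{s'=k(t',u,v)\}$, where $k$ has compact support in the interior and $|k|<\epsilon_0$. The characteristics of the graph solve Hamilton's equations for $-k$, with time $t'$. After a reparametrization of time, any compactly supported Hamiltonian of sufficiently small $C^0$-norm can be used. We choose $\varphi_j$ accordingly. We then realize $\varphi_j$ as the holonomy across the chart of $e_j^-$, and $\varphi_j^{-1}$ as the holonomy across the chart of $e_j^+$.

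Let $\Sigma'$ be the resulting hypersurface. It satisfies (P1). As a manifold with a $2$-form, it is obtained by cutting $\Sigma$ along the strips and gluing by the following rule:
\begin{equation}\label{eq_rule}
\begin{aligned}
&\text{a path arriving at } e_j^-(p) \text{ continues from } e_j^-(\varphi_j(p));\\
&\text{a path arriving at } e_j^+(p) \text{ continues from } e_j^+(\varphi_j^{-1}(p)).
\end{aligned}
\end{equation}

\subsection{The characteristics of $\Sigma'$}
The bookkeeping in this subsection is modeled on \cite{KK}. We call the characteristics of $\Sigma'$ \emph{trajectories}, and view them as paths in $\Sigma$ with the jumps \eqref{eq_rule}. The word characteristic is kept for $\Sigma$. We work on the disjoint union of the $Q_j$ and drop the index $j$.

A point $p$ is a \emph{tongue point} if $u(p)<1$, and a \emph{bridge point} otherwise. For a tongue point we have $r(e^\pm(p))=u(p)$.

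By Lemma \ref{lem_strips} and Proposition \ref{prop_int}, a characteristic meets the strips as follows. It may first meet $e^-(q)$ for a tongue point $q$. It then runs through a sequence of bridges, and it may finally meet $e^+(q')$ for a tongue point $q'$. If $q$ is a tongue point with $u(q)\neq0$, then $e^-(q)$ and $e^+(q)$ lie on the same characteristic. If $u(q)=0$, the characteristic through $e^-(q)$ never reaches $t=T$, and the one through $e^+(q)$ does not come from $t=-T$.

A characteristic through $e^\pm(q)$, for a tongue point $q$, lies in $\RR\cap\{r<1\}$. So Lemmas \ref{lem_strips}(d) and \ref{lem_phi}(b) give the key inequality:
\begin{equation}\label{eq_key}
\begin{gathered}
\text{if the bridge of $p$ lies on the characteristic through $e^-(q)$ or $e^+(q)$,}\\
\text{where $q$ is a tongue point, then } u(\varphi(p))>|u(q)|.
\end{gathered}
\end{equation}

A trajectory has an \emph{opening} at $p$ when it arrives at $e^-(p)$, and a \emph{closing} at $p$ when it arrives at $e^+(p)$. We read these events as left and right parentheses. Thus an opening is \emph{matched} by the first later closing, if there is one, at which equally many openings and closings have occurred, counting from the given opening.

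\begin{lem}\label{lem_match}
Suppose that a trajectory has an opening at $p$, and let $q=\varphi(p)$.
\begin{itemize}
\item[(i)] If the opening is matched, then the matching closing is at $q$, and $u(q)\neq0$. The trajectory then resumes from $e^+(p)$.
\item[(ii)] If the opening is not matched, then $q$ is a tongue point. If there are later unmatched openings, the first of them is at a point whose bridge lies on the characteristic through $e^-(q)$. If there are none, the trajectory does not go to $t=+\infty$.
\end{itemize}
\end{lem}

\begin{proof}
If $q$ is a bridge point, the next event is the closing at $q$. So let $q$ be a tongue point, and let $\Lambda$ be the characteristic through $e^-(q)$.

The trajectory follows $\Lambda$ until it arrives at a bridge, where it has an opening. If this opening is matched and satisfies (i), the trajectory resumes at the end of that bridge, again on $\Lambda$. We then say that the bridge has been replaced by an excursion.

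We prove (i) by induction on the number of events between the opening and its match. All openings in between are matched and enclose fewer events. So the trajectory follows $\Lambda$, with bridges replaced by excursions, up to the matching closing. This closing is not at the end of a bridge of $\Lambda$, so it occurs at $e^+(q)$. In particular $u(q)\neq0$.

For (ii), we use (i) to see that the trajectory follows $\Lambda$ with excursions up to the next unmatched opening, which is at a bridge of $\Lambda$. If there is no such opening, it follows $\Lambda$ with excursions forever. It never reaches $e^+(q)$ along $\Lambda$, since that closing would match the given opening. Outside its excursions it therefore stays in $\{|t|\leq T\}$.
\end{proof}

\begin{lem}
$\Sigma'$ has no closed characteristics.
\end{lem}

\begin{proof}
Suppose that there is a periodic trajectory. Let $D$ be the number of its openings minus the number of its closings in one period. The height along the trajectory is the running count of openings minus closings.

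Assume $D>0$. The height tends to $+\infty$, so there are unmatched openings. They form a periodic sequence $p_1,p_2,\dots$. By Lemma \ref{lem_match}(ii), each $q_i=\varphi(p_i)$ is a tongue point, and the bridge of $p_{i+1}$ lies on the characteristic through $e^-(q_i)$. By \eqref{eq_key}, $u(q_{i+1})>|u(q_i)|$ for all $i$. This contradicts periodicity.

Assume $D<0$. Reversing time exchanges the roles of $e^-$ and $e^+$. It preserves the rule \eqref{eq_rule}, the description of the characteristics given above, and \eqref{eq_key}. So we are back in the previous case.

Assume $D=0$, which includes the case without events. Start at a moment of minimal height. Then every opening is matched. None is at a tongue point $p$, because by Lemma \ref{lem_strips}(a) a trajectory arriving at $e^-(p)$ comes straight from $t=-\infty$. By Lemma \ref{lem_match}(i), replacing the excursions from the minimal height by their bridges gives a closed characteristic $O_j$ of $\Sigma$. This characteristic contains the bridge of $p_*$. So the trajectory has a matched opening at $p_*$. But $u(\varphi(p_*))=0$, contradicting Lemma \ref{lem_match}(i).
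\end{proof}

\begin{lem}
$\Sigma'$ satisfies {\rm(P2)} and {\rm(P3)}.
\end{lem}

\begin{proof}
Consider a trajectory which comes from $t=-\infty$ along a characteristic $\Lambda$ and goes to $t=+\infty$. It has finitely many events. By Lemma \ref{lem_match}(ii), all its openings are matched.

If $\Lambda$ meets $e^-(p)$ for a tongue point $p$, this is the first event. The trajectory then resumes from $e^+(p)$ and leaves along the half-line above this point, with the same $(\theta,r)$.

Otherwise $\Lambda$ meets no $e^+(p)$ with $p$ a tongue point either, by (P2) for $\Sigma$. The trajectory then follows $\Lambda$ with excursions. So $\Lambda$ goes to $t=+\infty$, and the trajectory leaves along it. This proves (P2). It also shows that a trajectory entering with $r=0$ and $\theta\notin J$ is trapped.
\end{proof}

\subsection{The transverse analytic structure of $\Sigma'$}
The maps $\varphi_j$ have compact support, so they are not analytic. We absorb this defect by changing the analytic structure on the cylinder $F=\T^1\times\R\ni(\theta,r)$, which parametrizes the ends of the plug.

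Identify $Q_j\cap\{u<3\}$ with a rectangle in $F$ by $(\theta,r)=(\theta_j+v,u)$, and let $G_j=Q_j\cap\{u<2\}$. Choose $\rho>3$ so that all the bridges lie in $\{|r|<\rho\}$. Consider the compact subsets of $F$
$$K_1=\{|r|\leq\rho\}\setminus\bigcup_jG_j,\qquad K_2=\text{closure of }\bigcup_j\{p\in G_j:u(\varphi_j(p))\leq1\}.$$
Near $K_1$ take the standard analytic structure of $F$. Near $K_2$ take its pull-back by $\varphi_j$, extended by the identity across $\partial Q_j$. A point of $K_1\cap K_2$ lies either on $\partial Q_j$, near which $\varphi_j$ is the identity, or in $Q_j\cap\{u=2\}$, where $\varphi_j$ is analytic near that point by Lemma \ref{lem_phi}(c). So the two structures agree near $K_1\cap K_2$. They define an analytic structure near $K_1\cup K_2$, in which $dr\wedge d\theta$ is analytic.

By Proposition \ref{prop_approx}, there is a compactly supported symplectomorphism $\psi$ of $F$ which is analytic near $K_1\cup K_2$, from this structure to the standard one. Let $\A$ be the pull-back by $\psi$ of the standard structure of $F$. It is an analytic structure on all of $F$, which agrees near $K_1\cup K_2$ with the one just defined. In particular it is standard near $\partial G_j$.

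Let $\A_j$ be the analytic structure on $Q_j$ which equals $\A$ on $G_j$ and equals the original structure of $Q_j$ elsewhere. Let $\A_j'$ be its push-forward by $\varphi_j$. We claim that
\begin{equation}\label{eq_agree}
\A_j'\text{ is the original structure near }\{u\leq1\}\text{ and near }\partial Q_j.
\end{equation}
Indeed, suppose that $u(\varphi_j(p))\leq1$. Then $\varphi_j$ is analytic at $p$ from $\A_j$ to the original structure. This follows from the choice of $\A$ if $p\in G_j$, and from Lemma \ref{lem_phi}(c) otherwise. Near $\partial Q_j$, the map $\varphi_j$ is the identity and $\A_j$ is the original structure.

We now define a transverse analytic structure on $\Sigma$ cut along the strips.
\begin{itemize}
\item On the half-lines of Lemma \ref{lem_strips}(a) over $G_j$, and on $\{|r|\geq\rho\}$, use the projection to $(F,\A)$.
\item On the flow box of bridges over $Q_j$, use the projection to $(Q_j,\A_j')$.
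\item Everywhere else, keep the structure of $\Sigma$.
\end{itemize}
The first two regions have disjoint interiors, by Lemma \ref{lem_strips}. Along those parts of their boundaries which are not cuts, the new structure agrees with the old one. This follows from \eqref{eq_agree}, and from the fact that $\A$ is standard near $K_1$.

It remains to look at the cuts. Just before $e_j^-$ and just after $e_j^+$, the structure induced on $Q_j$ is $\A_j$. Just after $e_j^-$ and just before $e_j^+$ it is $\A_j'$, where we use \eqref{eq_agree} at the tongue points. The gluing maps $\varphi_j$ and $\varphi_j^{-1}$ in \eqref{eq_rule} are therefore analytic. We obtain a transverse analytic structure on $\Sigma'$ which, outside a compact set, is given by the projection to $(F,\A)$.

Finally, the symplectomorphism $\psi\times{\rm id}$ of $\NN_1=F\times\R^2$ preserves $\Pi$ and carries $\A$ to the standard structure. The image of $\Sigma'$ satisfies (P1)--(P4) and has no closed characteristics. \qed

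\section{Proof of Proposition \ref{prop_high}}\label{sec_high}

The plug below traps orbits on a torus with a linear flow, as in Wilson's construction and its Hamiltonian versions, compare \cite{Wi,Ke,GRZ}. The additional point is the transverse structure.

Since $d\geq2$, we can fix $\alpha\in\R^d$ with rationally independent components. The equation
\begin{equation}\label{eq_high}
s(t^2+s^2+|r|^2)=\langle\alpha,r\rangle
\end{equation}
defines a regular analytic hypersurface in $\R^{d+2}$. It is the graph of a continuous function $s=h_0(r,t)$, which is analytic away from the origin and satisfies $h_0(0,t)=0$.

Let $\chi(r,t)$ be a compactly supported function equal to $1$ near $\{0\}\times[-1,1]$. Let $\beta(t)$ have integral one and compact support in $(-\infty,-1)$. Let $g(r)$ be smooth and compactly supported, with
$$g(r)=-\int_{-\infty}^{-1}\chi h_0\,dt\qquad\text{near }r=0.$$
Set $h=\chi h_0+\beta(t)g(r)$ and $P^-=\T^d\times\{s=h(r,t)\}$.

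The hypersurface $P^-$ is smooth. It is given by \eqref{eq_high} near $\{r=0,|t|\leq1\}$, and it is flat outside a compact set. Replace $|r|^2$ by $|r|^2+\nu$ in \eqref{eq_high}, with $0\leq\nu\leq1$, keeping $\chi,\beta$ and $g$ fixed. This gives a smooth compactly supported isotopy from $P^-$ to the graph of a smooth function. So (P1) holds.

Along characteristics $r$ is constant. Away from the torus $\{r=t=s=0\}$ the coordinate $t$ is strictly increasing, and on this torus the flow is linear with direction $\pm\alpha$. So there are no closed characteristics. Those with $r\neq0$ go from $t=-\infty$ to $t=+\infty$. Those coming from $t=-\infty$ with $r=0$ converge to the torus.

On the open set filled by the characteristics which come from $t=-\infty$, we use the initial values of $(\theta,r)$ as analytic first integrals. As in (F1), the change of $\theta$ from $t=-\infty$ to $t=-1$ is $-\nabla_r\int_{-\infty}^{-1}h\,dt$, which vanishes near $r=0$. So this structure agrees at $t=-1$, for small $|r|$, with the natural structure of the analytic hypersurface \eqref{eq_high}. By holonomy, the two agree wherever both are defined in $\{|t|\leq1\}$, for small $|r|$. We use the natural structure there. We extend it by holonomy from $t=1$ to the region $t\geq1$, $|r|$ small. This again agrees with the first structure where $r\neq0$. We have defined a transverse analytic structure on all of $P^-$.

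Translate $P^-$ in $t$ so that it differs from $\Pi$ only within a compact subset of $\{t<0\}$. Complete it with its mirror image under $\mu$, as in \S\ref{sec_mirror}. The result satisfies (P1)--(P4) and has no closed characteristics. \qed

\appendix

\section{Basics on analytic manifolds and symplectic neighborhoods}\label{ap}

Manifolds are Hausdorff and second countable. By the theorems of Morrey and Grauert \cite{Mor,Gr}, every analytic manifold has a proper analytic embedding into a Euclidean space.

\smallskip
\noindent{\bf (A1) Approximation} (\cite{Wh,Gr}, see \cite[Chapter 2, \S5]{Hi}). Let $f:M\to N$ be a smooth map between analytic manifolds, and let $V'\Subset V$ be open subsets of $M$. Then $f$ is a $C^\infty$-limit of smooth maps which are analytic on $V'$ and equal to $f$ outside a fixed compact subset of $V$. The same holds for differential forms, as one sees by writing them in terms of the coordinates of an analytic embedding.

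\smallskip
\noindent{\bf (A2) Analytic de Rham theorem.} By Cartan's Theorem B for real-analytic manifolds \cite{Ca,Gr}, the sheaves of analytic forms have no higher cohomology. Together with the Poincar\'e lemma, this shows that the inclusion of analytic forms into smooth forms induces an isomorphism in cohomology. Consequently, if $\sigma_0$ is a smooth $1$-form and $d\sigma_0$ is analytic, then $\sigma_0=\sigma_1+df$ with $\sigma_1$ analytic and $f$ smooth.

\smallskip
\noindent{\bf (A3) Global equations.} A compact connected analytic hypersurface $Y\subset\R^N$ is the zero set of a proper analytic function having $0$ as a regular value.

To see this, cover $\R^N$ by open sets with regular local analytic equations for $Y$ which are positive in the unbounded component of the complement and negative in the bounded one. The logarithms of their quotients form an analytic cocycle. It is a coboundary by Theorem B, so there is a global regular equation $h$. By Whitney's approximation theorem \cite{Wh}, there is a positive analytic function $g$ such that $gh\to+\infty$ at infinity.

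\smallskip
\noindent{\bf (A4) Symplectic neighborhoods} (\cite{Go}). Let $Y$ be a compact piece of a coorientable smooth hypersurface in $(W,\omega)$. Let $\lambda$ be a $1$-form on $Y$ which does not vanish on $\ker\omega|_Y$. For small $\epsilon>0$, the inclusion of $Y=Y\times\{0\}$ extends to a smooth symplectic embedding of $(Y\times(-\epsilon,\epsilon),\,\omega|_Y+d(s\lambda))$ into $W$. Taking for $Y$ a flow box with time coordinate $t$, and $\lambda=dt$, one obtains the charts used above.

\end{document}
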